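\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{mthm*}{Main Theorem}
\newtheorem*{mcor*}{Main Corollary}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\newcommand{\dfn}[1]{\underline{#1}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}

\title{Limit trees for hyperbolic group automorphisms:\\ asymptotic periodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every automorphism of a hyperbolic group has a power under which each point of the Gromov compactification converges to a fixed point.
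This was conjectured by Levitt--Lustig, who proved it for free groups and, in the virtually torsion-free setting, for one-ended groups and for polynomially growing automorphisms.
We make no assumption on ends, growth, or torsion.

The proof descends through a sequence of limit trees, passing each orbit down to a point stabilizer in the form of an iterated turn.
As a corollary, all invariant probability measures on the boundary are supported on periodic points.
\end{abstract}

\section*{Introduction}

Mutanguha studies a free group automorphism through a descending sequence of limit trees: each tree carries an expanding homothety, and what the tree fails to see is passed to its point stabilizers as an \emph{iterated turn}~\cite{Mut22}.
That paper uses the descent to build universal trees.
Here we use it to follow individual orbits on the boundary of an arbitrary hyperbolic group.

\subsection*{Asymptotic periodicity for free groups}

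An automorphism~$\phi$ of a hyperbolic group~$\Gamma$ extends to a homeomorphism of the compact space $\overline\Gamma = \Gamma \cup \partial\Gamma$.
It has \emph{asymptotically periodic dynamics} if, for some $q \ge 1$, the sequence $(\phi^{qn}(x))_{n \ge 0}$ converges for every $x \in \overline\Gamma$.
Levitt--Lustig proved that all automorphisms of finitely generated free groups have this property~\cite[Theorem~I]{LL08}.
For a virtually torsion-free hyperbolic group~$\Gamma$, they also proved the following~\cite[Theorem~II]{LL08}:
\begin{enumerate}
\item the periods of periodic points in~$\overline\Gamma$ are bounded in terms of~$\Gamma$;
\item the orbit of each element of~$\Gamma$ is asymptotic to a periodic orbit; and
\item $\phi$ has asymptotically periodic dynamics if $\Gamma$ is one-ended or $\phi$ grows polynomially.
\end{enumerate}
Immediately after that statement, they conjecture that every automorphism of every hyperbolic group has asymptotically periodic dynamics.

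\subsection*{Asymptotic periodicity for hyperbolic groups}

Two cases were left.
The first is that of boundary points under an exponentially growing automorphism of a group with infinitely many ends.
As far as we know, this was open even for the free product of a closed surface group and a free group.
The second is that of groups not assumed to be virtually torsion-free.
We settle both.

\begin{mthm*}[Theorem~\ref{thm-main}]
Let $\phi\colon \Gamma \to \Gamma$ be an automorphism of a hyperbolic group. Then:
\begin{enumerate}
\item there is an integer $q \ge 1$ such that $\phi^{qn}(x)$ converges to a fixed point of~$\phi^q$ for every $x \in \Gamma \cup \partial\Gamma$; and
\item for every $w \in \Gamma$, the sequence $\phi^{n-1}(w)\cdots\phi(w)\,w$ has finitely many limit points in~$\overline\Gamma$.
\end{enumerate}
\end{mthm*}

\noindent\textbf{Some applications.}
The theorem rules out all recurrence other than periodicity.

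\begin{mcor*}[Corollary~\ref{cor-main}]
Every $\phi$-invariant probability measure on~$\partial\Gamma$ is supported on the fixed set of~$\phi^q$, and $\phi$ has zero topological entropy on~$\partial\Gamma$.
If $\Gamma$ is virtually torsion-free, then a single exponent~$q$ works for all automorphisms of~$\Gamma$.
\end{mcor*}

\begin{rmk}
Levitt--Lustig also expect a single exponent to work for all automorphisms of any hyperbolic group.
We obtain this uniformity only for virtually torsion-free groups; otherwise our exponent may depend on~$\phi$.
\end{rmk}

\subsection*{Some historical context}

The model for these results is Nielsen's theorem that a lift of a surface homeomorphism has periodic points on the circle at infinity.
On a circle, one periodic point controls every orbit, but on a Cantor set it does not.
For free groups, Gaboriau--Jaeger--Levitt--Lustig used limit trees to count attracting fixed points~\cite{GJLL98}.
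Levitt--Lustig then controlled all orbits by induction on the point stabilizers of such a tree.
We owe three ingredients to their paper: this induction, the role of the products $\phi^{n-1}(w)\cdots w$, and the simultaneous use of train tracks for $\phi$ and~$\phi^{-1}$.
Our treatment of invariant simplicial trees and JSJ decompositions also follows their strategy.

The hardest part of their proof~\cite[Sections~5--8]{LL08} handles boundary points when the invariant tree is not simplicial, by comparing several notions of length on relative train tracks.
We replace it with a count of illegal turns (Theorem~\ref{thm-neutral}) and a compactness argument (Lemma~\ref{lem-contracting}).
These need neither locally finite trees nor the index theory of~\cite{GL95}, which is why they apply to all hyperbolic groups.
They also give a new proof for free groups.

Train tracks are due to Bestvina--Handel~\cite{BH92}.
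They were extended to splittings over finite groups by Sykiotis~\cite{Syk04} and Lyman~\cite{Lym22}.
Lemma~\ref{lem-stagnation} is a version of a familiar principle: an iterated path acquires long legal segments, loses illegal turns, or becomes a Nielsen path.
That principle comes from Bestvina--Feighn--Handel~\cite{BFH97}; see also Brinkmann~\cite{Bri00} and, for free products, Dahmani--Li~\cite{DL22}.
More recent work on automorphisms of free products includes completely split train tracks~\cite{LymCT} and aperiodicity results for periodic conjugacy classes~\cite{Gue26}.

\subsection*{Proof outline}

Suppose $\Gamma$ has infinitely many ends.
We choose a splitting over finite groups that supports irreducible train tracks for $\phi$ and~$\phi^{-1}$, and we assume the theorem for its vertex groups.
If a train track is not expanding, then $\phi$ acts on a simplicial tree and a direct argument applies.

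Otherwise, $\phi$ acts on a limit tree by an expanding homothety.
The fixed point of the homothety singles out an invariant quasiconvex subgroup~$G$, possibly trivial.
This subgroup has an invariant simplicial tree, so the theorem holds for it.
The main step shows that each point of $\partial\Gamma \setminus \partial G$ has a neighbourhood that shrinks under forward iteration or under backward iteration, uniformly modulo~$G$.
By compactness, the orbit of the point is then asymptotically periodic modulo~$G$.
Its remaining motion is an iterated turn in~$G$, which we already understand.

This reduces the theorem to one-ended groups, where the JSJ tree is an invariant simplicial tree.
The two convergence criteria are stated in Section~\ref{SecMain} and proved in Section~\ref{SecConverge}.

\section{Preliminaries}\label{SecPrelims}

Throughout, $\Gamma$ is a hyperbolic group and $\overline\Gamma$ carries a fixed metric inducing its topology.
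We use the following standard facts without comment.
Finite subgroups have bounded order.
Every subgroup is finite, two-ended, or contains a nonabelian free group; in the last case it is \emph{nonelementary}.
Only finitely many elements fix three given boundary points.
If $g_n \to a$ and $g_n^{-1} \to b$ with $a,b \in \partial\Gamma$, then $g_n\xi \to a$ locally uniformly in $\xi \in \partial\Gamma\setminus\{b\}$.
A quasiconvex subgroup~$G$ is hyperbolic, $\overline G$ embeds in~$\overline\Gamma$, and $G$ acts properly discontinuously and cocompactly on $\partial\Gamma\setminus\partial G$ (see~\cite{Swe01}).

\subsection{Lifts and iterated turns}\label{SubsecLifts}

Fix an automorphism $\phi$ of~$\Gamma$ with mapping torus $M = \Gamma \rtimes_\phi \mathbb Z$.
The \dfn{degree} of an element of~$M$ is its image in~$\mathbb Z$, and a \dfn{lift} is an element of positive degree.
We also write $\phi$ for the stable letter.
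The group~$M$ acts on~$\Gamma$ by conjugation, hence on~$\overline\Gamma$; on~$\partial\Gamma$, this extends the usual action of~$\Gamma$.
For a lift~$s$, let $\Per(s) \le \Gamma$ be the subgroup of elements that commute with a positive power of~$s$.

The \dfn{limit set} of a sequence is the set of limits of its convergent subsequences.
We call $M$ \dfn{tame} if every lift~$s$ has these three properties:
\begin{enumerate}[label=(T\arabic*)]
\item the sequence $(s^n\xi)_{n \ge 0}$ has a finite limit set for every $\xi \in \partial\Gamma$;
\item some positive power of~$s$ fixes all $s$-periodic points of~$\partial\Gamma$; and
\item if $\Gamma$ is infinite, then $s$ has at least two periodic points in~$\partial\Gamma$.
\end{enumerate}
Each property holds for~$s$ if and only if it holds for a positive power of~$s$.
The group~$\Gamma$ is \dfn{tame} if all its mapping tori are.
Finite and two-ended groups are tame.
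If $\phi$ has finite order in $\Out(\Gamma)$, then $M$ is tame, since a power of each lift acts on~$\partial\Gamma$ as an element of~$\Gamma$.

An \dfn{iterated turn} is a sequence $(s^nt^{-n})_{n \ge 0}$ in~$\Gamma$, where $s$ and~$t$ are lifts of equal degree.
For $s = \phi$ and $t = w^{-1}\phi$, the terms are $\phi^{n-1}(w)\cdots\phi(w)w$; these are the products that define iterated turns in~\cite{Mut22}.
Although tameness only mentions the boundary, it also controls sequences in the group.

\begin{lem}\label{lem-turns}
Suppose $M$ is tame. Then:
\begin{enumerate}
\item every iterated turn has a finite limit set in~$\overline\Gamma$; and
\item every lift~$s$ has a positive power that centralizes~$\Per(s)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1): Set $g_n = s^nt^{-n}$.
If two terms coincide, then $s^k = t^k$ for some $k \ge 1$ and the sequence is periodic.
Otherwise, its limit set lies in~$\partial\Gamma$.
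By (T3), there is a finite $t$-invariant set $E \subset \partial\Gamma$ with at least two points.
Suppose $g_n \to a$ and $g_n^{-1} \to b$ along a subsequence, and pick $\xi \in E \setminus\{b\}$.
Then $g_n\xi \to a$ along this subsequence, and $g_n\xi \in s^nE$.
So $a$ lies in the limit set of the $s$-orbit of a point of~$E$.
By (T1), there are finitely many such points.

(2): This is clear if $\Per(s)$ is finitely generated, so assume it is nonelementary.
The set $\Pi$ of $s$-periodic points in~$\partial\Gamma$ is then infinite and $\Per(s)$-invariant.
Its pointwise stabilizer $A \le \Gamma$ is finite.
By (T2), some $s^q$ fixes $\Pi$ pointwise.
For $g \in \Per(s)$, the elements $s^{qn}gs^{-qn}$ agree with~$g$ on~$\Pi$, so they lie in~$gA$.
Thus the period of~$g$ under~$s^q$ is at most~$|A|$.
\end{proof}

\begin{lem}\label{lem-orbits}
Suppose $M$ acts on a set, and $\Gamma$ acts on it with finitely many orbits and finite stabilizers.
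For every lift~$s$, the $s$-periodic points form finitely many $\Per(s)$-orbits.
\end{lem}

\begin{proof}
Suppose $s^k$ fixes both $x$ and~$gx$, where $g \in \Gamma$.
Then $s^k$ and $g^{-1}s^kg$ have equal degree and lie in the $M$-stabilizer of~$x$, which is finite-by-cyclic.
So they have a common power, and $g \in \Per(s)$.
\end{proof}

\subsection{Simplicial trees and shadows}\label{SubsecShadows}

A \dfn{$\Gamma$-tree} is a simplicial tree, other than a point, with a minimal action of~$\Gamma$ without inversions.
Stabilizers are denoted by subscripts.
Fix a $\Gamma$-tree~$S$ whose edge stabilizers are finite or two-ended.
Its vertex stabilizers are quasiconvex~\cite[Proposition~1.2]{Bow98}.

Choose a base vertex~$o$.
For an oriented edge~$e$, let $H(e)$ be the set of $g \in \Gamma$ such that $e$ points towards~$go$.
This set is infinite and $\Gamma_e$-invariant.
The \dfn{shadow} $\Sh(e)$ is its set of accumulation points in~$\partial\Gamma$; it contains~$\partial\Gamma_e$.
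Moving $o$ changes $H(e)$ by finitely many cosets~$\Gamma_e g$, so shadows do not depend on~$o$.
In particular, if the action on~$S$ extends to~$M$, then $s\Sh(e) = \Sh(se)$ for all $s \in M$.

Extend $g \mapsto go$ to a Cayley graph of~$\Gamma$ by sending edges linearly to segments, and let $X_e$ be the preimage of the midpoint of~$e$.
It consists of finitely many $\Gamma_e$-orbits.
So the sets~$X_e$ are uniformly quasiconvex, and each ball meets finitely many of them.
Every path from $H(\bar e)$ to~$H(e)$ meets~$X_e$.

\begin{lem}\label{lem-shadows}{~}
\begin{enumerate}
\item $\Sh(e) \cup \Sh(\bar e) = \partial\Gamma$ and $\Sh(e) \cap \Sh(\bar e) = \partial\Gamma_e$.
\item If $e_1, e_2, \ldots$ are distinct edges pointing away from a given vertex, then the diameter of $H(e_n) \cup \Sh(e_n)$ tends to~$0$.
\item For each $\xi \in \partial\Gamma$ and each vertex~$v$, there is a reduced edge path $e_1e_2\cdots$ from~$v$, with $\xi \in \Sh(e_i)$ for all~$i$, that is infinite or ends at a vertex~$u$ with $\xi \in \partial\Gamma_u$.
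\end{enumerate}
\end{lem}

\begin{proof}
(1): If sequences in $H(e)$ and $H(\bar e)$ have the same limit, then so do points of~$X_e$ on the geodesics between them.

(2): Almost all $e_n$ point away from~$o$.
For these, geodesics from~$1$ to $H(e_n)$ meet the quasiconvex set~$X_{e_n}$.
So Gromov products in $H(e_n)$ are at least the distance from $1$ to~$X_{e_n}$, minus a constant.
This distance tends to infinity.

(3): Fix a geodesic ray to~$\xi$ in the Cayley graph.
If $\xi \notin \partial\Gamma_v$, then the ray eventually leaves each bounded neighbourhood of~$\Gamma_v$.
So its image in~$S$ eventually stays beyond the midpoint of a single edge~$e_1$ at~$v$.
Repeat the argument at the other endpoint of~$e_1$.
\end{proof}

A \dfn{splitting} is a $\Gamma$-tree~$T$ with finite edge stabilizers.
A vertex is \dfn{infinite} if its stabilizer is infinite; the other vertices have finite valence.
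In a splitting, $\Sh(e)$ and $\Sh(\bar e)$ are disjoint and hence open.
Lemma~\ref{lem-shadows}(3) therefore gives each $\xi \in \partial\Gamma$ a unique \dfn{position}~$\xi_T$, which is an infinite vertex or an end of~$T$.
A point lies in $\Sh(e)$ exactly when $e$ points towards its position.
By Lemma~\ref{lem-shadows}(2), each end is the position of exactly one point~$\xi$, and $g_n \to \xi$ whenever $g_no$ tends to that end.

\subsection{Splittings and train tracks}\label{SubsecTrains}

Suppose $\Gamma$ has infinitely many ends, and let $\nu$ be a common multiple of the orders of its finite subgroups.
For a cocompact action on a simplicial tree~$T$, set
\[ \kappa(T) = \sum_{e} \frac{1}{|\Gamma_e|} - \sum_{v} \frac{1}{|\Gamma_v|} \in \frac{1}{\nu}\,\mathbb Z, \]
where the sums run over orbits of edges and vertices, and $1/\infty = 0$.
Let $r(T)$ be the number of orbits of infinite vertices.
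Elementary collapses preserve~$\kappa$, so $\kappa(T)$ depends only on the family $\mathcal E(T)$ of elliptic subgroups~\cite{For02}.

Every splitting satisfies $\kappa(T) > 0$ and $r(T) \le \nu\kappa(T) + 1$.
Indeed, if $r(T) = 0$, then $-\kappa(T)$ is the Euler characteristic of the virtually free group~$\Gamma$.
Otherwise, make the quotient graph of groups reduced and choose a spanning forest rooted at the infinite vertices.
This pairs each remaining vertex with an edge that has a smaller group, and it leaves at least $r(T)-1$ edges unpaired.

Now let $T, T'$ be splittings with $\mathcal E(T) \subset \mathcal E(T')$.
For an infinite vertex~$v$ of~$T'$, let $T_v \subset T$ be the minimal $\Gamma_v$-invariant subtree.
Blowing up~$T'$ with these subtrees gives a tree with elliptic family~$\mathcal E(T)$, so
\begin{equation}\label{eq-kappa}
\kappa(T) = \kappa(T') + \sum_v \kappa(T_v).
\end{equation}
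Here $\kappa(T_v) \ge 0$, with equality exactly when $T_v$ is a point or $\Gamma_v$ is two-ended.
Hence a strict inclusion $\mathcal E(T) \subsetneq \mathcal E(T')$ strictly lowers the pair $(\kappa, -r)$ in the lexicographic order.

By Dunwoody's theorem~\cite{Dun85}, there is a splitting~$T_0$ whose vertex stabilizers are finite or one-ended.
We call the one-ended ones the \dfn{factors} of~$\Gamma$, and set $\kappa(\Gamma) = \kappa(T_0)$.
Factors are elliptic in every splitting.
Applying~\eqref{eq-kappa} to~$T_0$ gives:

\begin{lem}\label{lem-complexity}
A vertex stabilizer~$\Gamma_v$ in a splitting of~$\Gamma$ is finite, two-ended, a factor of~$\Gamma$, or a group with infinitely many ends.
In the last case, $\kappa(\Gamma_v) \le \kappa(\Gamma) - 1/\nu$, and the factors of~$\Gamma_v$ are factors of~$\Gamma$. \qed
\end{lem}

A \dfn{train track} for~$\phi$ is a $\phi$-equivariant map $\tau\colon T \to T$ of a splitting that sends vertices to vertices and whose iterates are all injective on edges.
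It is \dfn{irreducible} if its transition matrix on orbits of edges is irreducible.

\begin{thm}[cf.~\cite{BH92, Syk04, Lym22}]\label{thm-tt}
There are irreducible train tracks $\tau\colon T \to T$ for~$\phi$ and $\tau'\colon T' \to T'$ for~$\phi^{-1}$ such that $\mathcal E(T) = \mathcal E(T')$ and this family is $\phi$-invariant.
\end{thm}

\begin{proof}
The family $\mathcal E(T_0)$ is $\phi$-invariant.
Among splittings with $\phi$-invariant elliptic family, choose one that minimizes $(\kappa,-r)$.
The main theorem of~\cite{Lym22} says that an automorphism preserving the elliptic family of a splitting is represented by a relative train track on a splitting with the same family.
Collapsing all strata below the top one gives an irreducible train track $\tau\colon T \to T$.
Equivariance gives $\phi(\mathcal E(T)) \subset \mathcal E(T)$, and equality holds because twisting by~$\phi$ preserves $(\kappa,-r)$.
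By minimality, $\mathcal E(T)$ is the chosen family.
The same argument applies to~$\phi^{-1}$.
\end{proof}

Let $\lambda \ge 1$ be the Perron--Frobenius eigenvalue of~$\tau$.
Give $T$ the metric~$d$ in which $\tau$ stretches every edge uniformly by~$\lambda$.
We record three properties.
First, all edge stabilizers have the same order, since $\phi(\Gamma_e)$ fixes $\tau(e)$ and $\tau$ is irreducible.
Second, $\tau$ permutes the infinite vertices, since their stabilizers are the maximal infinite elliptic subgroups.
Third, $\tau$ is a quasi-isometry, since there is a $\phi^{-1}$-equivariant Lipschitz map $T \to T$.
In particular, $(\phi\xi)_T = \tau(\xi_T)$ for all $\xi \in \partial\Gamma$.

If $\lambda = 1$, then $\tau$ maps edges bijectively to edges, by the first property.
It is then a simplicial automorphism, and the action on~$T$ extends to~$M$.
If $\lambda > 1$, we call $\tau$ \dfn{expanding}.

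\section{Limit trees}\label{SecLimits}

In this section, both train tracks from Theorem~\ref{thm-tt} are expanding.
Fix a lift $s = g\phi^k$.
We replace $\tau$ with $g\tau^k$ and $\lambda$ with~$\lambda^k$, so that $\tau$ represents~$s$.
Similarly, we let $\tau'$ represent~$s^{-1}$.
The three properties above still hold, and irreducibility is not used again.

\subsection{Legal segments}

The map~$\tau$ induces a map~$D\tau$ on directions.
Two directions at a point are in the same \dfn{gate} if an iterate of~$D\tau$ identifies them.
A turn is a pair of distinct directions at a point; it is \dfn{illegal} if they are in the same gate.
Let $I[x,y]$ be the number of illegal turns taken by the segment $[x,y]$, and call the segment \dfn{legal} if $I[x,y] = 0$.
Legal segments are stretched by~$\lambda$ onto legal segments, so $I[\tau x,\tau y] \le I[x,y]$.

As all edge stabilizers have the same order, $D\tau$ is injective on each $\Gamma$-orbit of directions.
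So gates are finite, and there are finitely many orbits of illegal turns.

A continuous quasi-isometry of a tree has bounded cancellation: for some~$C_0$, the point $\tau(y)$ is within $C_0$ of $[\tau x,\tau z]$ whenever $y \in [x,z]$.
Fix a base vertex $o \in T$, and set
\[ C = C_0 + d(o,\tau o), \qquad B = 1 + \frac{2C}{\lambda-1}. \]
A legal segment is \dfn{long} if its length is at least~$B$.
For a long oriented legal segment~$\sigma$, let $\sigma^{(1)}$ be $\tau(\sigma)$ with length~$C$ removed from each end.
Iterating gives long legal segments $\sigma^{(m)}$ of length at least~$\lambda^m$.
Bounded cancellation implies:

\begin{lem}\label{lem-survive}
Suppose $[x,y]$ traverses a long legal segment~$\sigma$.
If $x', y'$ are within $d(o,\tau o)$ of $\tau x, \tau y$ respectively, then $[x',y']$ traverses~$\sigma^{(1)}$.
The same holds if $y$ is an end and $y' = \tau y$. \qed
\end{lem}

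The \dfn{limit tree}~$Y$ is the metric space associated to the $\Gamma$-invariant pseudometric
\[ d_\infty(x,y) = \lim_{n \to \infty} \lambda^{-n} d(\tau^nx,\tau^ny) \]
on~$T$.
Legal segments embed isometrically in~$Y$, and $\tau$ induces a $\lambda$-homothety of~$Y$.

\subsection{Folds and Nielsen paths}

A \dfn{fold} is a nondegenerate segment $[a,b]$ with midpoint~$c$ such that:
\begin{enumerate}
\item the \dfn{legs} $[c,a]$ and $[c,b]$ are legal; and
\item for each $r < d(c,a)$, an iterate of~$\tau$ identifies the two points of $[a,b]$ at distance~$r$ from~$c$.
\end{enumerate}
The turn at~$c$ is then illegal.
By Lemma~\ref{lem-survive}, legs have length at most~$B$.
A fold is \dfn{persistent} if no iterate of~$\tau$ identifies its endpoints.
The \dfn{carrier} of a fold is the smallest edge path containing it.
The next lemma is our substitute for local finiteness of~$T$.

\begin{lem}\label{lem-carriers}
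There are finitely many orbits of carriers, and finitely many orbits of persistent folds.
\end{lem}

\begin{proof}
Up to translation, there are finitely many choices for the illegal turn.
Starting there, move along both legs at unit speed.
A choice arises only when one of the two moving points $a', b'$ is a vertex in the interior of its leg.
This happens a bounded number of times.
An iterate of~$\tau$ identifies $a'$ and~$b'$, so they are not both infinite vertices.
Say there are finitely many directions at~$b'$.
The outgoing directions at $a'$ and~$b'$ are identified by an iterate of~$D\tau$.
Once the direction at~$b'$ is chosen, the direction at~$a'$ is therefore confined to one gate, which is finite.
This proves the first claim.

The folds in a carrier are nested, and there is a largest one.
Only this one can be persistent.
\end{proof}

If $[a,b]$ is a persistent fold, then so is $\tau_*[a,b] = [\tau a,\tau b]$.
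A \dfn{Nielsen path} is a persistent fold whose $\Gamma$-orbit is $\tau_*$-periodic.
By Lemma~\ref{lem-carriers}, some iterate of~$\tau_*$ sends all persistent folds to Nielsen paths.
As edge stabilizers are finite, only finitely many Nielsen paths overlap any given edge.

Let $\cP \subset T$ consist of the infinite vertices and the endpoints of Nielsen paths.
It is a finite union of orbits.
The map~$\tau$ permutes~$\cP$, and $\tau_*$ permutes the Nielsen paths.
Indeed, both maps permute the relevant orbits, and we have already dealt with infinite vertices.
The remaining stabilizers are finite, and their orders cannot decrease around a cycle of orbits.
So these orders are constant on each cycle, and each orbit maps bijectively to the next.

\begin{lem}\label{lem-stagnation}
For each $R > 0$, there is an integer $K \ge 1$ with the following property.
Suppose $I[\tau^Kx,\tau^Ky] = I[x,y] \ge 1$ and $[\tau^Kx,\tau^Ky]$ has no legal segment longer than~$R$.
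Then there is a segment $[z,z']$ that is a concatenation of Nielsen paths, such that $[\tau^Kx,z]$ and $[z',\tau^Ky]$ are legal.
If $x,y \in \cP$, then $z = \tau^Kx$ and $z' = \tau^Ky$.
\end{lem}

\begin{proof}
Using the finiteness statements above, choose $K_0$ and $\epsilon > 0$ such that:
\begin{enumerate}
\item $D\tau^{K_0}$ identifies the two directions of every illegal turn;
\item $\tau^{K_0}$ identifies the endpoints of every fold whose carrier contains no persistent fold;
\item $\tau_*^{K_0}$ sends persistent folds to Nielsen paths; and
\item the set formed by $\cP$ and all endpoints of persistent folds is $\epsilon$-separated.
\end{enumerate}
Take $K \ge 2K_0$ with $\lambda^{-K}(R+2B) < \epsilon$.

Let $\sigma_0, \ldots, \sigma_m$ be the maximal legal segments of $[x,y]$.
The number of illegal turns is constant for $K$ steps.
So each $\sigma_j$ contributes a nondegenerate segment to $[\tau^nx,\tau^ny]$ for $n \le K$, and cancellation occurs only between neighbours.
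For $1 \le j \le m$, there are thus points $a_j \in \sigma_{j-1}$ and $b_j \in \sigma_j$ that $\tau^K$ sends to the vertex of the $j$-th illegal turn of $[\tau^Kx,\tau^Ky]$.

By~(1), there is some cancellation at this turn during the last $K_0$ steps.
Hence $[a_j,b_j]$ is a fold whose endpoints are not identified by~$\tau^{K-K_0}$.
By~(2), it extends within its carrier to a persistent fold $[z_j,z_j']$.
The legs of $\tau_*^K[z_j,z_j']$ are the images of $[a_j,z_j]$ and $[b_j,z_j']$.
So both of these segments have length at most~$\lambda^{-K}B$.

For $j < m$, we also have $d(b_j,a_{j+1}) \le \lambda^{-K}R$.
By~(4), $z_j' = z_{j+1}$, and this point lies strictly between $b_j$ and~$a_{j+1}$.
So consecutive folds meet at legal turns.
By~(3), the points $z = \tau^Kz_1$ and $z' = \tau^Kz_m'$ bound a concatenation of Nielsen paths.
The segment $[x,z_1]$ lies in the smallest edge path containing~$\sigma_0$, so it is legal.
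Its length is at most $\lambda^{-K}(R+B)$, so it is degenerate if $x \in \cP$.
The same applies to $[z_m',y]$.
\end{proof}

\subsection{Point stabilizers}\label{SubsecStab}

A \dfn{class} is a nonempty fibre of the map $\cP \to Y$.
The classes are permuted by~$\Gamma$ and by~$\tau$.
The endpoints of a Nielsen path lie in the same class.
No interior point of the path lies in that class, since the legs embed in~$Y$.

\begin{lem}\label{lem-class}
The segment between two points of a class is a concatenation of Nielsen paths.
\end{lem}

\begin{proof}
Let $x \ne y$ be in the same class.
The segments $[\tau^nx,\tau^ny]$ are nondegenerate.
As $d_\infty(x,y) = 0$, they are not legal and contain no long legal segment.
Their number of illegal turns is eventually constant.
By Lemma~\ref{lem-stagnation}, some $[\tau^nx,\tau^ny]$ is a concatenation of Nielsen paths.
The $\tau_*^n$-preimages of these Nielsen paths form a path from $x$ to~$y$, because $\tau$ is injective on~$\cP$.
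This path does not backtrack, since $D\tau^n$ sends the two directions at each junction to distinct directions.
\end{proof}

An expanding homothety has at most one fixed point, so at most one class is $\tau$-invariant.
If there is such a class~$\cC$, let $G \le \Gamma$ be its stabilizer; this is the stabilizer of the fixed point in~$Y$.
Otherwise, let $G$ be trivial.
In both cases $s$ normalizes~$G$, and $N = \langle G, s\rangle$ is a mapping torus of~$G$.

\begin{prop}\label{prop-stab}{~}
\begin{enumerate}
\item The group $N$ acts on a simplicial tree on which $G$ acts cocompactly with finite edge stabilizers. Each vertex stabilizer in~$G$ is finite or is a vertex stabilizer of~$T$.
\item For each $g \in G$, we have $d(o,\, s^ngs^{-n} o) = O(|n|)$ as $n \to \pm\infty$.
\item The subgroup~$G$ is quasiconvex.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume the invariant class~$\cC$ exists.
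The group~$N$ acts on~$\cC$, with $s$ acting as~$\tau$.
An element of~$\Gamma$ that takes one point of~$\cC$ into~$\cC$ belongs to~$G$.
So $G$ contains $\Gamma_z$ for each $z \in \cC$.
For the same reason, $G$ has finitely many orbits on~$\cC$ and on the Nielsen paths with endpoints in~$\cC$.

(1): Remove $\cC$ from its convex hull in~$T$, and call the resulting components \emph{stars}.
Let $S$ be the bipartite tree in which each star is joined to its boundary points in~$\cC$.
By Lemma~\ref{lem-class}, two points of~$\cC$ bound a common star exactly when they are the endpoints of a Nielsen path.
The boundaries of stars are thus the maximal sets of two or more points pairwise joined by Nielsen paths.
This description is $N$-invariant, so $N$ acts on~$S$.
A star has finitely many boundary points, since finitely many Nielsen paths begin with a given direction.
So stars have finite stabilizers in~$G$, and~(1) follows.

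(2): Fix $z \in \cC$.
The distance in~$S$ from $z$ to $s^ngs^{-n}z$ is $O(|n|)$, and Nielsen paths have bounded length in~$T$.

(3): Subdivide $T$ at~$\cP$, and define the finite sets~$X_e$ of Section~\ref{SubsecShadows} using the base vertex~$z$.
For $v \in \cC$, let $X_v$ be the union of the sets $X_e$ over the edges at~$v$.
It consists of finitely many $\Gamma_v$-orbits.
So the sets~$X_v$ are uniformly quasiconvex and lie in a bounded neighbourhood of~$G$.
For $g \in G$, a geodesic from $1$ to~$g$ meets, in order, the sets $X_e$ for the edges of $[z,gz]$.
The sets $X_e$ along one Nielsen path have a union of bounded diameter.
By Lemma~\ref{lem-class}, the geodesic is made of pieces of bounded length, alternating with pieces whose endpoints are close to a single~$X_v$.
Hence it stays uniformly close to~$G$.
\end{proof}

\subsection{Characterizing neutral points}

A point $\xi \in \partial\Gamma$ is \dfn{forward expanding} if $[o,(s^n\xi)_T]$ contains a long legal segment for some $n \in \mathbb Z$.
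We define \dfn{backward expanding} in the same way, using $\tau'$ and a base vertex $o' \in T'$.
A point is \dfn{neutral} if it is neither.
The next theorem is a boundary counterpart of the dichotomy in~\cite{Mut22}, where an iterated turn either grows polynomially or contains long leaf segments.

\begin{thm}\label{thm-neutral}
Every neutral point lies in~$\partial G$.
\end{thm}

\begin{proof}
Let $\xi$ be neutral, and set $\rho_n = [o,(s^n\xi)_T]$ for $n \in \mathbb Z$.
In the first three steps, we assume $\xi_T$ is an end and show that it is an end of the convex hull of a class.
Let $K$ be given by Lemma~\ref{lem-stagnation} for $R = 2B$.

\smallskip
\noindent\emph{Step 1: pulling segments back.}
If $s\xi \ne \xi$, let $\ell_n$ be the line from $(s^{n+1}\xi)_T$ to $(s^n\xi)_T$.
If $s\xi = \xi$, let $\ell_n = \rho_0$ for all~$n$.
In both cases $\ell_n \subset \rho_n \cup \rho_{n+1}$, so its legal segments have length at most~$2B$.
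For $x \in \ell_n$, let $\beta(x)$ be the last point of~$\ell_{n-1}$ that $\tau$ maps to~$x$.
This is defined on all of~$\ell_n$ in the first case, and on a subray in the second.
The map $\beta$ is strictly increasing and proper, and it sends nonvertices to nonvertices.

From now on, $x$ and~$y$ are nonvertices of~$\ell_0$.
Write $x_n = \beta^n(x) \in \ell_{-n}$ whenever this is defined.
The numbers $I[x_n,y_n]$ are nondecreasing in~$n$.
We say $[x,y]$ \emph{stagnates} if $I[x_{n+K},y_{n+K}] = I[x_n,y_n]$ for some $n \ge 0$.

\smallskip
\noindent\emph{Step 2: all segments in some subray of~$\ell_0$ towards~$\xi_T$ stagnate.}
Suppose first that $s\xi = \xi$.
The integer-valued function $\delta(x) = I[o,\beta x] - I[o,x]$ is nondecreasing, because
\[ \delta(y) - \delta(x) = I[\beta x,\beta y] - I[x,y] \qquad\text{for } x < y. \]
If $\delta$ is never positive, then it is eventually constant.
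In that case $I[x_K,y_K] = I[x,y]$ for all sufficiently distant $x$ and~$y$, and the step is complete.
If $\delta$ is somewhere positive, then $\beta(x) > x$ on a subray.

So we may assume that all iterates of~$\beta$ are defined on the nonvertices of a subray, whether or not $s\xi = \xi$.
Choose an equivariant quasi-isometry $\iota\colon T \to T'$.
The maps $\iota$ and $\tau'\iota\tau$ are both $\Gamma$-equivariant, so they are a bounded distance apart.
Hence $\iota x_{n+1}$ is uniformly close to $\tau'(\iota x_n)$.
The number of $\tau'$-illegal turns in $[\iota x_n,\iota y_n]$ therefore increases by a bounded amount at each step.
The endpoints of this segment are uniformly close to rays of the form $[o',(s^m\xi)_{T'}]$.
Since $\xi$ is not backward expanding, the $\tau'$-legal subsegments of $[\iota x_n,\iota y_n]$ have uniformly bounded length.
So its length grows at most linearly, at a rate independent of $x$ and~$y$.
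Returning to~$T$, we obtain
\begin{equation}\label{eq-linear}
I[x_n,y_n] \le A(x,y) + C_1 n \qquad (n \ge 0),
\end{equation}
where $C_1$ does not depend on $x$ or~$y$.

Suppose $[x,y]$ contains $p$ disjoint segments that do not stagnate.
Their pullbacks remain disjoint, and each gains an illegal turn every $K$ steps.
Thus $I[x_{jK},y_{jK}] \ge pj$ for all $j \ge 0$.
By~\eqref{eq-linear}, $p \le C_1K$.
So some subray contains no such segment.

\smallskip
\noindent\emph{Step 3: finding the class.}
Let $[x,y]$ be a stagnating segment longer than~$2B$.
Apply Lemma~\ref{lem-stagnation} to $[x_{n+K},y_{n+K}]$, and then apply~$\tau^n$.
We find that $x$ and~$y$ are joined by legal segments to two points of one class.
After length $2B$ is removed from each end, $[x,y]$ lies in the convex hull of that class.
Now fix $x$ in the subray from Step~2, and let $y \to \xi_T$.
Only finitely many convex hulls of classes contain a given edge.
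So one class~$\cC'$ occurs for arbitrarily distant~$y$, and $\xi_T$ is an end of its convex hull.

\smallskip
\noindent\emph{Step 4: the class is invariant.}
If $\xi_T$ is an end, pick any $z \in \cC'$.
If $\xi_T$ is an infinite vertex, let $z = \xi_T$ and let $\cC'$ be its class.
For $n \ge 0$, the path from $\tau^nz$ to $(s^n\xi)_T$ lies in the convex hull of~$\tau^n\cC'$.
By Lemma~\ref{lem-class}, its legal segments have length at most~$2B$.
This path and~$\rho_n$ cover $[o,\tau^nz]$, whose legal segments therefore have length at most~$3B$.
Moreover, $I[o,\tau^nz]$ increases by a bounded amount at each step.
Hence $d(o,\tau^nz) = O(n)$, and so $d_\infty(z,\tau z) = 0$.
Thus $\cC'$ is the invariant class~$\cC$.

If $\xi_T = z$, then $\xi \in \partial\Gamma_z \subset \partial G$.
Otherwise, $\xi_T$ is a limit of points of~$\cC$.
We may take these points in one $G$-orbit, and again $\xi \in \partial G$.
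\end{proof}

\subsection{Contracting neighbourhoods}

A point of~$\partial\Gamma$ is \dfn{forward contracting} for~$N$ if it has a neighbourhood~$U$ with
\[ \sup_{g \in G}\ \diam(gs^nU) \to 0 \quad\text{as } n \to +\infty. \]
It is \dfn{backward contracting} if the same holds as $n \to -\infty$.
Both conditions are open and $N$-invariant.

\begin{cor}\label{cor-contracting}
Every point of $\partial\Gamma \setminus \partial G$ is forward or backward contracting for~$N$.
\end{cor}

\begin{proof}
By Theorem~\ref{thm-neutral}, such a point~$\xi$ is not neutral.
Suppose it is forward expanding.
After applying a power of~$s$, we may assume $[o,\xi_T]$ traverses a long legal edge path~$\sigma$.
Let $U$ be the shadow of the last edge of~$\sigma$; this is a neighbourhood of~$\xi$.
By Lemma~\ref{lem-survive}, $[go,\eta_T]$ traverses $g\sigma^{(n)}$ for all $g \in G$, $n \ge 1$, and $\eta \in gs^nU$.

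The segment $[o,go]$ contains no long legal segment.
Otherwise, Lemma~\ref{lem-survive} would make $d(o,s^mgs^{-m}o)$ grow exponentially, contrary to Proposition~\ref{prop-stab}(2).
So $[o,\eta_T]$ traverses all of $g\sigma^{(n)}$ except possibly an initial segment of length~$B$.
Hence $gs^nU$ lies in the shadow of one edge pointing away from~$o$, whose distance from~$o$ tends to infinity uniformly in~$g$.
By Lemma~\ref{lem-shadows}(2), $\xi$ is forward contracting.

Proposition~\ref{prop-stab}(2) also holds in the quasi-isometric tree~$T'$.
So the same argument shows that backward expanding points are backward contracting.
\end{proof}

\section{Main induction}\label{SecMain}

We need two criteria for passing from subgroups to~$\Gamma$.
Their proofs use only Section~\ref{SecPrelims}, and we defer them to Section~\ref{SecConverge}.
When $M$ acts on a $\Gamma$-tree, each vertex stabilizer~$M_v$ is a mapping torus of~$\Gamma_v$, because there are finitely many $\Gamma$-orbits of vertices.

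\begin{lem}[simplicial criterion]\label{lem-simplicial}
Let $S$ be a $\Gamma$-tree with finite or two-ended edge stabilizers, in which all sufficiently long segments have finite stabilizers.
Suppose the action extends to~$M$ and:
\begin{enumerate}
\item each vertex stabilizer~$M_v$ is tame; and
\item for each lift~$s$, the $s$-periodic edges form finitely many $\Per(s)$-orbits.
\end{enumerate}
Then $M$ is tame.
\end{lem}

\noindent By Lemma~\ref{lem-orbits}, the second condition is automatic when $S$ is a splitting.

\begin{lem}[contraction criterion]\label{lem-contracting}
Suppose $\Gamma$ is nonelementary, a lift~$s$ normalizes a quasiconvex subgroup~$G$, and $N = \langle G,s\rangle$ is tame.
If every point of $\partial\Gamma\setminus\partial G$ is forward or backward contracting for~$N$, then $s$ satisfies \textup{(T1)--(T3)}.
\end{lem}

\subsection{Groups with infinitely many ends}

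Suppose $\Gamma$ has infinitely many ends and its factors are tame.
Fix an automorphism~$\phi$, and let $T, T'$ be the splittings from Theorem~\ref{thm-tt}.
By Lemma~\ref{lem-complexity} and induction on~$\kappa(\Gamma)$, their vertex stabilizers are tame.
If one of the two train tracks is not expanding, then $M$ acts on its splitting, and $M$ is tame by Lemma~\ref{lem-simplicial}.

Now assume both are expanding.
Let $s$ be a lift, and define $G$ and~$N$ as in Section~\ref{SubsecStab}.
If $G$ fixes a point in the tree from Proposition~\ref{prop-stab}(1), then $G$ is finite or a vertex stabilizer of~$T$, so $N$ is tame.
If not, the minimal $G$-invariant subtree is $N$-invariant, and $N$ is tame by Lemma~\ref{lem-simplicial}.
Corollary~\ref{cor-contracting} and Lemma~\ref{lem-contracting} now show that $s$ satisfies (T1)--(T3).
We have proved:

\begin{prop}\label{prop-ends}
A hyperbolic group with infinitely many ends is tame if its factors are tame.
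In particular, finitely generated virtually free groups are tame. \qed
\end{prop}

\subsection{One-ended groups}

Edge stabilizers are now infinite, so the second condition of Lemma~\ref{lem-simplicial} needs an argument.

\begin{lem}\label{lem-bipartite}
Suppose $M$ acts on a $\Gamma$-tree~$S$ with two-ended edge stabilizers, preserving a bipartition into black and white vertices.
Assume that:
\begin{enumerate}
\item the stabilizers in~$\Gamma$ of black vertices are pairwise distinct maximal two-ended subgroups; and
\item for each white vertex~$u$, either $\Gamma_u$ is virtually free or $M_u$ has finite image in $\Out(\Gamma_u)$.
\end{enumerate}
Then $M$ is tame.
\end{lem}

\begin{proof}
A segment containing two black vertices has finite stabilizer.
All groups $M_v$ are tame, by Proposition~\ref{prop-ends} and Section~\ref{SubsecLifts}.
It remains to check the second condition of Lemma~\ref{lem-simplicial}.

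Fix a white vertex~$u$, and call a lift $t \in M_u$ \emph{large} if $\Per(t) \cap \Gamma_u$ is nonelementary.
We claim that there are finitely many large lifts, up to $\Gamma_u$-conjugacy and having a common power.

If $M_u$ has finite image in $\Out(\Gamma_u)$, then some lift $t_0 \in M_u$ centralizes~$\Gamma_u$.
A large lift has a power $gt_0^k$ with $g \in \Gamma_u$, and $g$ must have finite order.
So every large lift shares a power with~$t_0$.

If $\Gamma_u$ is virtually free and nonelementary, choose a characteristic free subgroup~$F$ of finite index and a lift $t_0 \in M_u$.
Suppose $t_1, \ldots, t_m$ are inequivalent large lifts.
After passing to powers, they lie in $\langle F,t_0\rangle$, have equal degree, and each centralizes a nonabelian subgroup of~$F$.
They induce representatives of one outer automorphism of~$F$, no two of which are conjugate by an inner automorphism.
Bestvina--Handel proved that at most $\operatorname{rank}(F)-1$ such representatives have nonabelian fixed subgroups~\cite[Corollary~6.4]{BH92}.
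This proves the claim.

Now fix a lift $s \in M$, and let $P$ be its subtree of periodic points.
For each edge~$e$ of~$P$, a power of~$s$ centralizes a characteristic infinite cyclic subgroup of~$\Gamma_e$.
Let $W$ be the set of white vertices with valence at least two in~$P$.
For $u \in W$, the group $A_u = \Per(s) \cap \Gamma_u$ is nonelementary, so a power of~$s$ is a large lift in~$M_u$.
An element of~$\Gamma$ that conjugates a power of~$s$ to a power of~$s$ lies in~$\Per(s)$.
By the claim, $W$ therefore consists of finitely many $\Per(s)$-orbits.

For $u \in W$, the group~$A_u$ is quasiconvex.
In the first case of the claim, it equals~$\Gamma_u$.
In the second, it is the fixed subgroup of a power of~$s$ by Lemma~\ref{lem-turns}(2), so it is finitely generated~\cite{BH92}.
If $e$ is an edge of~$P$ at~$u$, then a geodesic joining the two points of~$\partial\Gamma_e$ stays uniformly close to both $X_e$ and~$A_u$.
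So some $A_u$-translate of~$X_e$ meets a fixed ball.
Hence the edges of~$P$ at~$u$ form finitely many $A_u$-orbits.

Finally, black vertices have finite valence.
If $W$ is empty, then $P$ is finite.
Otherwise, each black vertex of~$P$ is adjacent in~$P$ to a vertex of~$W$.
In both cases, the edges of~$P$ form finitely many $\Per(s)$-orbits.
\end{proof}

\begin{prop}\label{prop-oneended}
One-ended hyperbolic groups are tame.
\end{prop}

\begin{proof}
We use the canonical JSJ tree over two-ended subgroups, for which torsion is allowed; see \cite{Bow98}, \cite[Section~5]{Lev05}, and \cite[Sections~3--4]{GL15}.
This tree is invariant under all automorphisms.
If it is not a point, then it is bipartite, with black vertices as in Lemma~\ref{lem-bipartite}(1).
Each white vertex~$u$ is hanging Fuchsian or rigid.
In the first case $\Gamma_u$ is virtually free, and in the second the automorphisms of~$\Gamma$ fixing~$u$ have finite image in $\Out(\Gamma_u)$.
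So Lemma~\ref{lem-bipartite} applies.

If the JSJ tree is a point, then either $\Out(\Gamma)$ is finite, and we are done, or the quotient of~$\Gamma$ by its maximal finite normal subgroup is virtually a closed surface group.
Tameness concerns only the action on the boundary.
Passing to a characteristic subgroup of the quotient, we may assume $\Gamma$ is the fundamental group of a closed orientable surface.

By the Nielsen--Thurston classification, a power of the mapping class of~$\phi$ is trivial, fixes an essential simple closed curve, or is pseudo-Anosov.
The first case is clear.
In the second, apply Lemma~\ref{lem-bipartite} to the barycentric subdivision of the tree dual to the curve.
In the third, each lift has a periodic point on the circle~$\partial\Gamma$, by Nielsen's theorem or~\cite[Theorem~II]{LL08}.
A power of the lift then has a nonempty finite set of fixed points, alternately attracting and repelling~\cite[Theorem~5.5]{CB88}.
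This gives (T1)--(T3).
\end{proof}

\subsection{Asymptotic periodicity}

By Propositions~\ref{prop-ends} and~\ref{prop-oneended}, every hyperbolic group is tame.

\begin{thm}\label{thm-main}
Let $\phi\colon \Gamma \to \Gamma$ be an automorphism of a hyperbolic group. Then:
\begin{enumerate}
\item there is an integer $q \ge 1$ such that $\phi^{qn}(x)$ converges to a fixed point of~$\phi^q$ for every $x \in \overline\Gamma$; and
\item for every $w \in \Gamma$, the sequence $\phi^{n-1}(w)\cdots\phi(w)\,w$ has a finite limit set.
\end{enumerate}
\end{thm}

\begin{proof}
The second statement is Lemma~\ref{lem-turns}(1).
For $g \in \Gamma$ and $t = g\phi g^{-1}$, the element $\phi^n(g)$ is the product $(\phi^nt^{-n})g$ in~$M$.
So the same lemma, together with (T1), shows that every orbit in~$\overline\Gamma$ has a finite limit set.
For a homeomorphism of a compact metric space, such an orbit is asymptotic to a periodic orbit (see~\cite[Lemma~1.2]{LL08}).
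By (T2) and Lemma~\ref{lem-turns}(2), some $\phi^q$ fixes all periodic points in~$\overline\Gamma$.
\end{proof}

\begin{cor}\label{cor-main}
Every $\phi$-invariant probability measure on~$\partial\Gamma$ is supported on the fixed set of~$\phi^q$, and $\phi$ has zero topological entropy on~$\partial\Gamma$.
If $\Gamma$ is virtually torsion-free, then $q$ can be chosen to depend only on~$\Gamma$.
\end{cor}

\begin{proof}
By the theorem, every recurrent point of~$\phi^q$ is fixed.
The first two claims follow from Poincar\'e recurrence and the variational principle.
The last follows from the bound on periods in~\cite[Theorem~II(1)]{LL08}.
\end{proof}

\section{Convergence criteria}\label{SecConverge}

The first proof adapts the simplicial arguments of~\cite{LL08}.
The second is a compactness argument for the action of~$N$ on the complement of~$\partial G$.

\subsection{Proof of Lemma~\ref{lem-simplicial}}

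Fix a lift~$s$, which we freely replace with positive powers.

\smallskip
\noindent\emph{Case 1: $s$ translates along an axis in~$S$.}
Let $(e_n)_{n \in \mathbb Z}$ be the edges of the axis, oriented by the translation.
By Lemma~\ref{lem-shadows}(2), the nested intersections $\bigcap_n \Sh(e_n)$ and $\bigcap_n \Sh(\bar e_n)$ are single points $\xi^+$ and~$\xi^-$.
Both are fixed by~$s$.
If they were equal, then the groups $\Gamma_{e_n}$ would share a boundary point and be commensurable.
Arbitrarily long segments would then have infinite stabilizers, so $\xi^+ \ne \xi^-$.
Every $\xi \ne \xi^-$ lies in some $\Sh(e_n)$, and hence $s^k\xi \to \xi^+$.
This proves (T1)--(T3).

\smallskip
\noindent\emph{Case 2: $s$ fixes a vertex.}
Let $P$ be the subtree of $s$-periodic points.
The group $\Per(s)$ acts cocompactly on~$P$.
So it is generated by finitely many elements and finitely many subgroups $\Per(s) \cap \Gamma_u$ with $u \in P$.
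By Lemma~\ref{lem-turns}(2) applied to the groups~$M_u$, we may assume $s$ centralizes~$\Per(s)$.
We may also assume $s$ fixes a finite fundamental domain for~$P$, and hence all of~$P$.

Let $\xi \in \partial\Gamma$, and follow the path from Lemma~\ref{lem-shadows}(3), starting at a vertex of~$P$.
If the path is a ray in~$P$, then $\xi$ is the only point in the shadows of all its edges, so $s\xi = \xi$.
If the path ends at a vertex $u \in P$, then $\xi \in \partial\Gamma_u$, and its orbit has a finite limit set because $M_u$ is tame.

Otherwise, the path leaves~$P$ through an edge~$e$ at a vertex $u \in P$.
The edges $s^ne$ are distinct.
There are finitely many $\Gamma_u$-orbits of edges at~$u$, so some lift $t \in M_u$ fixes~$e$ and has the same degree as a power~$s^k$.
Then $s^{kn}e = g_ne$ for the iterated turn $g_n = s^{kn}t^{-n}$ in~$\Gamma_u$.
Fix $h \in H(e)$.
Since $s^{kn}\xi \in \Sh(g_ne)$ and $g_nh \in H(g_ne)$, the distance between these two points tends to~$0$ by Lemma~\ref{lem-shadows}(2).
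By Lemma~\ref{lem-turns}(1) for~$M_u$, the orbit of~$\xi$ has a finite limit set, and this set lies in~$\partial\Gamma_u$.
This proves (T1).

The same discussion shows that each periodic point is fixed or lies in $\partial\Gamma_u$ for some $u \in P$.
These vertices form finitely many orbits under~$\Per(s)$, which commutes with~$s$.
So (T2) follows from tameness of the groups~$M_u$.

If some $\Gamma_u$ with $u \in P$ is infinite, then (T3) follows in the same way.
Otherwise, all vertices of~$P$ have finite valence in~$S$, which forces $P = S$.
Then $\Per(s)$ has finite index in~$\Gamma$, and $s$ fixes $\partial\Gamma$ pointwise. \qed

\subsection{Proof of Lemma~\ref{lem-contracting}}

Set $\Omega = \partial\Gamma \setminus \partial G$, and choose a compact set $L \subset \Omega$ with $GL = \Omega$.
A \emph{contracting ball} is a closed ball in~$\partial\Gamma$ that lies in~$\Omega$ and shrinks as in the definition of a forward or backward contracting point.
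Let $Z$ be the set of points in~$\Omega$ that are fixed by some lift in~$N$.
For $\eta \in Z$, the orbit $N\eta$ is a finite union of $G$-orbits, so it is closed and discrete in~$\Omega$.

\smallskip
\noindent\emph{Proof of} (T1).
Points of~$\partial G$ are covered by tameness of~$N$, so let $\xi \in \Omega$.
We claim that $t^m\xi$ converges in~$\Omega$ for some lift $t \in N$.

Choose $s_n \in Gs^n$ with $s_n\xi \in L$, and pass to a subsequence along which $s_n\xi \to \zeta \in L$.
Let $U$ be a contracting ball of radius~$r$ centred at~$\zeta$.
Choose indices $i \ll j$ in the subsequence such that $s_i\xi$ and $s_j\xi$ are within $r/2$ of~$\zeta$, and set $t_0 = s_js_i^{-1}$.

If $U$ contracts forward, then $\diam(t_0U) < r/2$, so $t_0U \subset U$.
The nested sets $t_0^mU$ shrink to a point.
The claim holds with $t = s_i^{-1}t_0s_i$.

If $U$ contracts backward, then $t_0^{-1}U \subset U$, and the sets $t_0^{-m}U$ shrink to a point $\eta \in Z \cap U$.
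For large $n$ in the subsequence, the set $s_n^{-1}U$ contains both $\xi$ and~$s_n^{-1}\eta$, and its diameter tends to~$0$.
As $N\eta$ is closed in~$\Omega$, we get $\xi \in N\eta$.
So $\xi$ is fixed by a lift in~$N$, and the claim holds again.

Let $t$ be given by the claim, with $t^m\xi \to \xi_\infty \in \Omega$.
Choose $k$ so that $s^k$ and~$t$ have equal degree.
Then
\[ s^{km}\xi = g_m\,(t^m\xi), \qquad\text{where } g_m = s^{km}t^{-m} \in G. \]
By Lemma~\ref{lem-turns}(1) for~$N$, the iterated turn~$(g_m)$ has a finite limit set in~$\overline G$.
Along a subsequence on which $g_m$ equals a fixed $g \in G$, the points $s^{km}\xi$ tend to~$g\xi_\infty$.
Along a subsequence on which $g_m \to a \in \partial G$, they tend to~$a$, because $\xi_\infty \notin \partial G$.
So the orbit of~$\xi$ has a finite limit set.

\smallskip
\noindent\emph{Proof of} (T2).
Suppose $\eta, \eta' \in Z$ lie in one contracting ball, and let $t \in N$ be a lift fixing~$\eta$.
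Then $t^m\eta' \to \eta$ as $m \to +\infty$ or as $m \to -\infty$.
Since $N\eta'$ is closed and discrete, $t^m\eta' = \eta$ for some~$m$, and so $\eta' = \eta$.
Finitely many contracting balls cover~$L$, so $Z$ consists of finitely many $G$-orbits.
Stabilizers in~$G$ of points of~$\Omega$ are finite.
By Lemmas~\ref{lem-orbits} and~\ref{lem-turns}(2) applied to~$N$, a power of~$s$ fixes all periodic points in~$Z$.
Every other periodic point lies in~$\partial G$, where tameness of~$N$ applies.

\smallskip
\noindent\emph{Proof of} (T3).
If $G$ is infinite, this follows from tameness of~$N$.
Otherwise, $\Omega = \partial\Gamma$.
If every point were forward contracting, then $\partial\Gamma = s^n\partial\Gamma$ would be covered by a fixed number of arbitrarily small sets.
This is impossible, as $\partial\Gamma$ is infinite.
So the points that are not forward contracting form a nonempty closed invariant set.
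The same holds for the points that are not backward contracting.
These two sets are disjoint by hypothesis, and each contains a periodic point by (T1). \qed

\begin{thebibliography}{GJLL98}

\bibitem[BFH97]{BFH97}
M.~Bestvina, M.~Feighn, and M.~Handel.
Laminations, trees, and irreducible automorphisms of free groups.
\emph{Geom. Funct. Anal.} 7 (1997), 215--244.

\bibitem[BH92]{BH92}
M.~Bestvina and M.~Handel.
Train tracks and automorphisms of free groups.
\emph{Ann. of Math.} 135 (1992), 1--51.

\bibitem[Bow98]{Bow98}
B.~H. Bowditch.
Cut points and canonical splittings of hyperbolic groups.
\emph{Acta Math.} 180 (1998), 145--186.

\bibitem[Bri00]{Bri00}
P.~Brinkmann.
Hyperbolic automorphisms of free groups.
\emph{Geom. Funct. Anal.} 10 (2000), 1071--1089.

\bibitem[CB88]{CB88}
A.~J. Casson and S.~A. Bleiler.
\emph{Automorphisms of surfaces after Nielsen and Thurston}.
Cambridge University Press, 1988.

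\bibitem[DL22]{DL22}
F.~Dahmani and R.~Li.
Relative hyperbolicity for automorphisms of free products and free groups.
\emph{J. Topol. Anal.} 14 (2022), 55--92.

\bibitem[Dun85]{Dun85}
M.~J. Dunwoody.
The accessibility of finitely presented groups.
\emph{Invent. Math.} 81 (1985), 449--457.

\bibitem[For02]{For02}
M.~Forester.
Deformation and rigidity of simplicial group actions on trees.
\emph{Geom. Topol.} 6 (2002), 219--267.

\bibitem[GJLL98]{GJLL98}
D.~Gaboriau, A.~Jaeger, G.~Levitt, and M.~Lustig.
An index for counting fixed points of automorphisms of free groups.
\emph{Duke Math. J.} 93 (1998), 425--452.

\bibitem[GL95]{GL95}
D.~Gaboriau and G.~Levitt.
The rank of actions on $\mathbb R$-trees.
\emph{Ann. Sci. \'Ecole Norm. Sup.} 28 (1995), 549--570.

\bibitem[Gue26]{Gue26}
Y.~Guerch.
Aperiodicity properties of automorphism groups of free products.
arXiv:2601.03947.

\bibitem[GL15]{GL15}
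V.~Guirardel and G.~Levitt.
Splittings and automorphisms of relatively hyperbolic groups.
\emph{Groups Geom. Dyn.} 9 (2015), 599--663.

\bibitem[Lev05]{Lev05}
G.~Levitt.
Automorphisms of hyperbolic groups and graphs of groups.
\emph{Geom. Dedicata} 114 (2005), 49--70.

\bibitem[LL08]{LL08}
G.~Levitt and M.~Lustig.
Automorphisms of free groups have asymptotically periodic dynamics.
\emph{J. Reine Angew. Math.} 619 (2008), 1--36.
Numbering follows arXiv:math/0407437.

\bibitem[Lym22a]{Lym22}
R.~A. Lyman.
Train track maps on graphs of groups.
\emph{Groups Geom. Dyn.} 16 (2022), 1389--1422.

\bibitem[Lym22b]{LymCT}
R.~A. Lyman.
CTs for free products.
arXiv:2203.08868.

\bibitem[Mut22]{Mut22}
J.~P. Mutanguha.
Limit trees for free group automorphisms: universality.
arXiv:2210.01275.

\bibitem[Swe01]{Swe01}
E.~L. Swenson.
Quasi-convex groups of isometries of negatively curved spaces.
\emph{Topology Appl.} 110 (2001), 119--129.

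\bibitem[Syk04]{Syk04}
M.~Sykiotis.
Stable representatives for symmetric automorphisms of groups and the general form of the Scott conjecture.
\emph{Trans. Amer. Math. Soc.} 356 (2004), 2405--2441.

\end{thebibliography}

\end{document}
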